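\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\be{\mathbf{e}}

\title{Resonances of translation-invariant spin systems and monodromy group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linear relations among the energy levels of translation-invariant local Hamiltonians of qubits on a periodic lattice of arbitrary dimension.
For a fixed interaction range and all large cubic lattices, we prove that almost every such Hamiltonian has no integer relations among its eigenvalues except those among the traces of the momentum sectors.
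Consequently, the no-resonance conditions hold up to an order exponential in the volume.
In particular, the conjecture that generic translation-invariant Hamiltonians have non-degenerate gaps holds in every dimension once the range exceeds an absolute constant.
The starting point is the Riemann surface of the Bethe equations for the periodic TASEP.
Using its connected components, we show that the characteristic polynomial of the twisted XXZ ring in a tilted field has the largest possible Galois group for every length $L\geq 5$.
For nearest-neighbor rings, we also find the exact order at which the first resonance occurs.
\end{abstract}

\maketitle

\section{Introduction}

The equilibration of isolated quantum systems is one of the oldest problems in statistical mechanics.
Many rigorous results on it, from von Neumann's ergodic theorem \cite{vN} to \cite{Tas,Rei,LPSW}, start from an assumption on the spectrum.
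A Hamiltonian with eigenvalues $E_1,E_2,\dots$, listed with multiplicity, satisfies the \textit{$r$-th no-resonance condition} if
\[
E_{a_1}+\dots+E_{a_r}=E_{b_1}+\dots+E_{b_r}
\]
holds only when $(b_1,\dots,b_r)$ is a permutation of $(a_1,\dots,a_r)$.
The cases $r=1$ and $r=2$ are called non-degenerate spectrum and non-degenerate gaps.
See \cite{GE} for a review, and \cite{Mark,LPC} for the role of larger $r$.

When the couplings may vary from site to site, these conditions hold for almost all local Hamiltonians.
This was proved by Huang \cite{Huang} for $r=2$ and by Lee--Pilatowsky-Cameo--Choi \cite{LPC} for general $r$.
For translation-invariant Hamiltonians, the cases $r=1,2$ were conjectured by Huang--Harrow \cite[Conjectures 1 and 2]{HH}.
Pilatowsky-Cameo--Choi \cite{PC} stated the conjecture for qubits on $D$-dimensional periodic lattices, where it is a hypothesis of their thermalization theorem.
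The closest published result we know is due to Keating--Linden--Wells \cite{KLW}, who proved the case $r=1$ for qubit rings of odd prime length.
See also \cite{ST} for free fermions on rings of prime length, and \cite{BM} for computations of Galois groups of short Heisenberg chains.

As noted in \cite{KLW,HH}, one example for each lattice would suffice.
The difficulty is that a bounded number of couplings has to separate exponentially many levels.
Free fermions, which give the example in \cite{KLW}, have degenerate gaps.
For $D\geq 2$, the obvious solvable examples are classical models and arrays of identical chains, and these have highly degenerate spectra.

Our approach comes from the periodic totally asymmetric simple exclusion process (TASEP).
Following Prolhac \cite{Pro}, Iwao--Motegi \cite{IM} treated its Bethe equations as a single equation on a Riemann surface whose sheets are the $N$-element sets of roots of $t^N=w(1-t)^L$.
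They classified the connected components by monodromy.
They then used transpositions in the monodromy group to decide which sheets can have the same product of roots, which explains the degeneracy found by Golinelli--Mallick \cite{GM}.

In this paper, we apply this idea to resonances.
The Riemann surface controls certain level crossings of the XXZ chain.
A transverse field turns these crossings into transpositions in the monodromy group of a non-integrable chain, and this group in turn lets us rearrange the lines of a $D$-dimensional lattice.
We obtain:
\begin{enumerate}
\item the Galois group of the twisted XXZ ring in a tilted field for all $L\geq5$, which is the product of the symmetric groups of the momentum sectors (Theorem \ref{thm:ring}),
\item the transitivity of the Galois group on pairs of distinct eigenvalues with given momenta, in every dimension $D\geq 2$ (Theorem \ref{thm:torus}), and
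\item the no-resonance conditions for almost all translation-invariant Hamiltonians on a lattice $\Lambda$, up to an order asymptotic to $2^{|\Lambda|}/|\Lambda|$ (Theorem \ref{thm:main} and Corollary \ref{cor:order}). This order is exact for nearest-neighbor rings (Example \ref{ex:sharp}).
\end{enumerate}
For $D\geq2$, our proof uses interactions on $100\times 2$ rectangles, independently of $D$ and of the size of the lattice.
It does not cover nearest-neighbor interactions for $D\geq 2$, and we treat only qubits.

Section 2 recalls the Bethe ansatz and the Riemann surface, and Section 3 draws the consequences for level crossings.
In Sections 4 and 5, we compute the Galois group for the ring.
Section 6 deals with higher dimensions, and Section 7 with resonances.
A computation for $L=8$ is given in the Appendix.

\subsection{Notations}
Let $\Lambda=\ZZ/L_1\ZZ\times\dots\times\ZZ/L_D\ZZ$ and $L=L_1$.
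A \textit{configuration} is a subset of $\Lambda$, also written as a $01$-word.
Let $V$ be the Hilbert space of functions on configurations.
The joint eigenspaces $V_k$ of the translations are the \textit{momentum sectors}.
In Sections 2--5, we assume
\[
D=1,\qquad L\geq5,\qquad n:=\lfloor (L-1)/2\rfloor,
\]
and use the following notations.
\begin{itemize}
\item $V_\omega$ ($\omega^L=1$) is defined by $\psi(C+1)=\omega\psi(C)$. The $N$-particle subspaces of $V$ and $V_\omega$ are $V_N$ and $V_{N,\omega}$.
\item $(A\psi)(C)=\sum\psi(C')$, where $C'$ is obtained from $C$ by one hop $10\to01$.
\item $\hat N$ counts the particles, and $J$ counts the patterns $10$.
\item $S^{+}$ and $S^-$ are the sums over all sites of the creation and annihilation operators, and $X=S^++S^-$.
\end{itemize}
We use finite-dimensional perturbation theory as in \cite[Chapter II]{Kato}.

\section{XXZ chain and Riemann surface}

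\subsection{Bethe vectors}

We consider
\begin{equation}\label{eq:H}
H=H_0+\mu\hat N+\epsilon X,\qquad H_0=pA+qA^*-\Delta J.
\end{equation}
For $q=\bar p$ and real $\Delta,\mu,\epsilon$, this is the XXZ ring with a uniform twist (a Dzyaloshinskii--Moriya term) in a tilted field.
For $q=0$ and $\Delta=1$, $H_0$ is the TASEP generator with fugacity $p$.

We recall the Bethe ansatz \cite{Bax,Nol,GS}.
Suppose that distinct non-zero numbers $x_1,\dots,x_N$ satisfy
\begin{equation}\label{eq:Bethe}
x_i^L=(-1)^{N-1}\prod_{j\neq i}\frac{q+px_ix_j-\Delta x_i}{q+px_ix_j-\Delta x_j}.
\end{equation}
Then the vector
\[
\psi(j_1<\dots<j_N)=\sum_{\sigma\in S_N}\mathrm{sgn}(\sigma)\prod_{a<b}(q+px_{\sigma a}x_{\sigma b}-\Delta x_{\sigma a})\prod_a x_{\sigma a}^{j_a}
\]
has momentum $\omega=\prod x_i$, and $H_0\psi=E\psi$ with $E=\sum(px_i+q/x_i-\Delta)$.
Moreover, let $\tau(y)$ be the six-vertex transfer matrix with weights $(a_1,a_2,b_1,b_2,c_1c_2)=(y,py,q,1,q+py^2-\Delta y)$.
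Its entries are polynomials in $y,p,q,\Delta$, and $\tau(y)\psi=\Theta(y)\psi$, where
\begin{equation}\label{eq:TQ}
\Theta(y)\prod_j(y-x_j)=y^L\prod_j(q+pyx_j-\Delta x_j)+(-1)^N\prod_j(q+pyx_j-\Delta y).
\end{equation}

Let $I$ be a set of $N$ roots of $\zeta^L=(-1)^{N-1}$, and put $s_I=\sum_{\zeta\in I}\zeta$.
For $q^L\neq(-p)^L$, \eqref{eq:Bethe} has a unique solution holomorphic near $\Delta=0$ and equal to $I$ at $\Delta=0$.
At $\Delta=0$, its vector $\psi_I$ is a non-zero multiple of the Slater determinant $\det(\zeta^{j_a})$.
Hence the $\psi_I$ form a basis of $V_N$.
First order perturbation theory gives
\begin{equation}\label{eq:first}
E_I=ps_I+q\bar s_I-\Delta\,\frac{N(L-N)+|s_I|^2}{L}+O(\Delta^2).
\end{equation}

From now on, we fix $p\in\CC$, $q=\bar p$ and a real $\Delta$ such that $p,q,\Delta$ are algebraically independent over $\QQ$.
A \textit{level} is a triple $c=(N_c,\omega,E_c)$, where $E_c$ is an eigenvalue of $H_0$ on $V_{N_c,\omega}$.
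Let $P_c$ be the projection onto its eigenspace.
We call $c$ \textit{simple} if $P_c$ has rank one.
A pair of levels $(a,b)$ is \textit{adjacent} if they have the same momentum and $N_b=N_a+1$.

By algebraic independence, the field generated over $\overline{\QQ}(p,q,\Delta)$ by the numbers $E_c$ is isomorphic to the field generated by the series $E_I$.
We fix an isomorphism and regard each $E_c$ as one of these series.
Algebraic relations among the $E_c$ are then identities in $p,q,\Delta$.

The particle-hole exchange composed with the reflection commutes with $H_0$.
Thus each level $c$ has a \textit{dual} $c^\vee=(L-N_c,\bar\omega,E_c)$.

\begin{lemma}\label{lem:Cauchy}
If $(a,b)$ is adjacent, then $P_aXP_b\neq0$.
\end{lemma}
\begin{proof}
It suffices to show $\langle\psi_I,S^-\psi_{I'}\rangle\neq0$ at $\Delta=0$, when $|I'|=|I|+1$ and the momenta agree.
This is the known form factor of the XX chain (cf.\ \cite{CIKT}).
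By translation invariance and the Cauchy--Binet formula, it is a non-zero multiple of the determinant with rows indexed by $\eta\in I'$ and with columns
\[
1\qquad\text{and}\qquad\sum_{j=0}^{L-1}(\eta/\zeta)^j=\frac{2\zeta}{\zeta-\eta}\quad(\zeta\in I).
\]
A non-trivial linear combination of these functions of $\eta$ has at most $|I|$ zeros, so the determinant is not zero.
\end{proof}

\subsection{TASEP limit}

Let $\cE_I(p)$ be $E_I$ at $q=0$, $\Delta=1$.
It is a Laurent series in $1/p$ with leading term $s_Ip$.
For $\xi^L=1$, let $\Xi$ be the multiplication by $\prod_{j\in C}\xi^j$.
Since $\Xi^{-1}A\Xi=\xi A$, the characteristic polynomial of $pA-J$ on $V_N$ has coefficients in $\CC[p^L]$.
Hence conjugation over $\CC(p^L)$ permutes the $\cE_I$ with $|I|=N$ and preserves their multiplicities.

Let $0<N<L$.
With $t_i=1-1/(px_i)$, the Bethe equations and the energy become
\begin{equation}\label{eq:curve}
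\frac{t_i^N}{(1-t_i)^L}=w,\qquad p^L=(-1)^{N-1}\frac{w}{\prod_i t_i},\qquad \cE=\sum_i\frac{t_i}{1-t_i}.
\end{equation}
Write $w=(-1)^{N-1}\varrho^L$.
Near $w=\infty$, the roots of $t^N=w(1-t)^L$ are $t_\zeta=1-(\varrho\zeta)^{-1}+\cdots$, and $\cE_I$ is obtained by choosing the $t_\zeta$ with $\zeta\in I$.
Thus $p^L$ and $\cE$ are meromorphic functions on the Riemann surface of \cite{Pro,IM}, whose sheets are labeled by $I$.

Put $L'=L/\gcd(L,N)$.
A \textit{package} is an orbit of the $L'$-th roots of unity on the labels $\zeta$.
By \cite[Lemma 3.1]{IM}, the monodromy group of the roots $t_\zeta$ contains every permutation that preserves each package.

\begin{lemma}\label{lem:curve}
\begin{enumerate}
\item If $I$ and $I'$ have the same number of elements in each package, then $\cE_I$ and $\cE_{I'}$ are conjugate over $\CC(p^L)$.
\item Unless $I$ is a union of packages, $\cE_I$ has a conjugate $\cE_{I'}$ with $s_{I'}\neq0$.
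\item If $|I|=|I'|$, $\cE_I=\cE_{I'}$ and $s_I\neq0$, then $I\setminus I'$ is a union of packages.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The two sheets lie in one connected component.
A polynomial relation between $\cE$ and $p^L$ on one sheet holds on the whole component.

(2) Replacing an element of $I$ by an unused element of its package changes $s_I$.

(3) Put $\rho=N/L$ and $s_{I,k}=\sum_{\zeta\in I}\zeta^{-k}$.
Lagrange inversion of $1-t_\zeta=t_\zeta^\rho/(\varrho\zeta)$ gives
\begin{gather*}
\log p=\log\varrho-\frac1L\sum_{k\geq1}\frac{(-1)^k}{k}\binom{k\rho-1}{k-1}s_{I,k}\,\varrho^{-k},\\
\cE_I=s_I\varrho+N(\rho-1)+\sum_{k\geq1}\frac{(-1)^k}{k}\binom{k\rho}{k+1}s_{I,k}\,\varrho^{-k}.
\end{gather*}
Both binomial coefficients vanish exactly when $L'\mid k$.
Suppose that $k$ is the least index with $L'\nmid k$ and $s_{I,k}\neq s_{I',k}$.
Then the two functions $\varrho(p)$ first differ at order $p^{1-k}$.
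As $s_I=s_{I'}\ne0$, so do $\cE_I$ and $\cE_{I'}$, which is a contradiction.
Hence the Fourier transform of $1_I-1_{I'}$ is supported on multiples of $L'$, that is, $1_I-1_{I'}$ is constant on packages.
\end{proof}

\subsection{Ising limit}

We continue all the $\cE_I$ along one path to $p=0$.
Each level then has an expansion
\begin{equation}\label{eq:Ising}
\cE_c=-j_c+\lambda_cp+o(p).
\end{equation}
For fixed $N,\omega,j$, the $\lambda_c$ are the eigenvalues, with multiplicity, of the compression of $A$ to the subspace $J=j$ of $V_{N,\omega}$.
For $0<N<L$, we have $1\leq j_c\leq\min(N,L-N)$, and $V_{N,\omega}$ has exactly one level $f_N$ with $j=1$.
This level is simple.

\begin{lemma}\label{lem:Ising}
\begin{enumerate}
\item $\cE_{f_N}=-1+\omega p^N+O(p^{N+1})$ for $N<L/2$, and $\cE_{f_{N}}=-1+O(p^{N})$ for $N=L/2$.
\item $\lambda_c=0$ if $j_c<\min(N_c,L-N_c)$ or $j_c=L/2$.
\item Consider the levels with $N_c=j_c=n$.
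If $L$ is odd, there is one for each $\omega$, and $\lambda_c=\bar\omega^2$.
If $L$ is even, there are $n+1$ with momenta $\pm\omega$, at least $\lfloor(n+1)/2\rfloor$ for each sign, and
$\lambda_c=2\bar\omega\cos\frac{l\pi}{n+2}$ $(1\leq l\leq n+1)$.
In both cases, the non-zero $\lambda_c$ are pairwise distinct as $c$ runs over all momenta.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first correction is a sum over the shortest sequences of hops from a single block to a single block.
With fewer than $L-N$ hops some hole stays in place, so every particle has to move.
Thus at least $N$ hops are needed.
For $N<L/2$, there is a unique sequence of length $N$.
It translates the block by one site, and its energy denominators equal $1$.

(2) The hops preserving $J$ are $0100\to0010$ and $1101\to1011$.
They move a bond $00$ two steps to the left, or a bond $11$ two steps to the right, and such bonds never pass each other.
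If both kinds are present, or neither, the compression of $A$ is nilpotent.

(3) For odd $L$ there is one bond $00$, and the hop is a translation by $-2$.
For even $L$ there are two, one at an even and one at an odd position.
Let $\psi_r$ be the value of $\psi\in V_\omega\oplus V_{-\omega}$ when they are at $0$ and $2r+1$ ($0\leq r\leq n$).
The compression is $(A\psi)_r=\psi_{r-1}+\bar\omega^2\psi_{r+1}$ with $\psi_{-1}=\psi_{n+1}=0$, which has the stated eigenvalues.
The translation by one site exchanges $r$ and $n-r$, which gives the bound for each sign.
\end{proof}

\section{Level crossings}

At $\epsilon=0$, the eigenvalues of $H$ are $E_c+N_c\mu$.
An adjacent pair $(a,b)$ \textit{crosses} at $\mu=E_a-E_b$.
For a given $\mu_0$, the levels are partitioned into \textit{strings}, which are the maximal sequences in which consecutive levels are adjacent and cross at $\mu_0$.
A level is \textit{free} at $\mu_0$ if it is alone in its string.

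\begin{prop}\label{prop:middle}
Every level with $N=n$ or $N=L-n$ is simple, and is never an interior member of a string.
\end{prop}
\begin{proof}
By duality, we may take $N=n$.
Since $\gcd(L,n)\leq2$, a package has more than $n$ elements.
By Lemma \ref{lem:curve} (2) and (3), each $\cE_I$ is conjugate to a simple eigenvalue on $V_n$, so it is simple.

An interior member gives a relation $\cE_{I_-}+\cE_{I_+}=2\cE_I$ with $|I|=n$ and $|I_\pm|=n\pm1$.
We may conjugate it over $\CC(p^L)$.
If $L$ is even, we arrange $s_I\neq0$.
One side of $s_{I_-}+s_{I_+}=2s_I$ lies in $\QQ(e^{2\pi i/L})$, and the other in $e^{\pi i/L}\QQ(e^{2\pi i/L})$.
This is impossible, since $e^{\pi i/L}\notin\QQ(e^{2\pi i/L})$.

If $L$ is odd, there is only one package, so we can arrange that $\cE_I$ has $j=1$.
Then both $\cE_{I_\pm}$ have $j=1$, and the relation fails at order $p^{n-1}$ by Lemma \ref{lem:Ising} (1).
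\end{proof}

\begin{lemma}\label{lem:edge}
The adjacent pairs $(a,b)$ with $N_a=0$, those with $N_a=1$, and those with $N_b\geq L-1$ cross at three disjoint sets of points.
In particular, at any $\mu_0$ one of $f_1$, $f_{L-1}$ is free.
\end{lemma}
\begin{proof}
By \eqref{eq:first}, the coefficient of $\Delta$ in $E_a-E_b$ is $1$ in the first case, and $(L-4+|s_I|^2)/L\in(0,1)$ with $|I|=2$ in the second.
By duality, it is negative in the third.
\end{proof}

Fix $\omega$, and put $\mu_N=E_{f_N}-E_{f_{N+1}}$ for $1\leq N\leq L-2$.
In the expansion \eqref{eq:Ising}, $\mu_N$ vanishes to order at least $\min(N,L-1-N)$, with equality unless $2N=L-1$.
Hence
\begin{equation}\label{eq:muN}
\mu_N=\mu_{N'}\quad\Longrightarrow\quad N'=N\ \text{ or }\ N'=L-1-N.
\end{equation}
Moreover, $j$ is constant on every string at $\mu_N$.
By Lemma \ref{lem:Ising} (3), we can choose a level $\nu$ in $V_{n,\omega}$ with $j_\nu=n$, and with $\lambda_\nu\neq0$ if $L\neq6$.

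\begin{lemma}\label{lem:isolated}
\begin{enumerate}
\item No other adjacent pair, of any momentum, crosses at the same point as $(f_{n-1},\nu)$.
\item The level $\nu$ is free at $\mu_{n-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A pair $(a,b)$ crossing at this point has $j_b-j_a=n-1$ and $\lambda_b-\lambda_a=\lambda_\nu-\lambda_{f_{n-1}}$.

Let $n\geq3$.
Then $\lambda_b-\lambda_a=\lambda_\nu\neq0$, and $(j_a,j_b)$ is $(2,n+1)$ or $(1,n)$.
In the first case, $N_b=j_b=L/2$ and $\lambda_a=\lambda_b=0$, which is impossible.
In the second, $\lambda_a=0$ and $\lambda_b=\lambda_\nu$, so $b=\nu$ or $b=\nu^\vee$ by Lemma \ref{lem:Ising}.
If $b=\nu^\vee$, then $a=f_{n+1}^\vee$ and $E_{f_{n+1}}=E_{f_{n-1}}$, which fails at order $p^{n-1}$.

Let $n=2$.
Lemma \ref{lem:edge} excludes $N_a=0$.
For $N_a=1$ and momentum $\omega'$, we have $\lambda_b-\lambda_a=\lambda_b-\omega'$.
If $L=5$, these are the five distinct numbers $\omega'^3-\omega'$, none of modulus one, whereas $N_a\geq2$ gives a root of unity.
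If $L=6$, all $\lambda_c$ with $2\leq N_c\leq4$ lie in $\sqrt2\,\QQ(\sqrt{-3})$.
Thus $\lambda_b-\omega'$ determines $\omega'$ and $b$, and it does not arise from $N_a\geq2$.

(2) Otherwise there is a level $c$ with $N_c=n+1$, $j_c=n$ and $E_\nu-E_c=\mu_{n-1}$.
If $n\geq3$, then $\lambda_c=\lambda_\nu$, so $c=\nu^\vee$ and $\mu_{n-1}=0$, which is false.
If $n=2$, then $|\lambda_c-\lambda_\nu|=1$.
But this modulus is $|\omega^2-\bar\omega^2|\ne1$ for $L=5$, and $0$ or $\sqrt2$ for $L=6$.
\end{proof}

\section{Galois group}

Let $\chi_\omega(z)$ be the characteristic polynomial of \eqref{eq:H} on $V_\omega$, and let $\chi=\prod_\omega\chi_\omega$.
Let $G$ be the Galois group of $\chi$ over $\CC(\mu,\epsilon)$, acting on the set of distinct roots.
It coincides with the monodromy group.

\begin{thm}\label{thm:ring}
For $L\geq5$, the roots of $\chi$ are simple, and $G$ is the product over $\omega$ of the symmetric groups on the roots of $\chi_\omega$.
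\end{thm}

The proof occupies this section and the next.

\subsection{Local behavior of the roots}

For $\mu$ outside a finite set and small $\epsilon$, each root of $\chi_\omega$ is \textit{attached} to a level $c$.
It has the form $E_c+N_c\mu+\epsilon^2m+o(\epsilon^2)$, where $m$ runs over the eigenvalues of
\begin{equation}\label{eq:M}
M_c(\mu)=P_c\left[S^+(\mu-\tilde H)^{-1}S^--S^-(\mu+\tilde H)^{-1}S^+\right]P_c,\qquad \tilde H=H_0-E_c,
\end{equation}
on the range of $P_c$.
If $c$ is simple, its root $z_c$ is single-valued and holomorphic there.

Near a point $(\mu_0,0)$, we use the coordinates
\[
\mu=\mu_0+t,\qquad \epsilon=t\theta.
\]
Let $z_0$ be an eigenvalue of $H_0+\mu_0\hat N$ on $V_\omega$.
The roots near $z_0$ are $z_0+tu$.
As $t\to0$, the values $u$ tend, locally uniformly in $\theta$, to the eigenvalues of the compression $K(\theta)$ of $\hat N+\theta X$ to the eigenspace of $z_0$.
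This compression is a direct sum of matrices $K_{\mathcal S}(\theta)$, one for each string $\mathcal S$ with energy $z_0$.
Their characteristic polynomials are pairwise coprime, as one sees at $\theta=0$.

\begin{lemma}\label{lem:transposition}
$G$ contains the transposition of $z_{f_{n-1}}$ and $z_\nu$.
\end{lemma}
\begin{proof}
Let $\mu_0$ be the crossing point of the pair.
By Lemma \ref{lem:isolated} (1), every other level $c$, of any momentum, is free, and its values $u$ tend to $N_c$.
For the pair, the two values $u_\pm$ tend to
\[
n-\tfrac12\pm\tfrac12\sqrt{1+4\alpha\theta^2},\qquad\alpha=\|P_{f_{n-1}}XP_\nu\|^2>0.
\]
On the segment from $0$ to $\theta_0=i/(2\sqrt\alpha)$, these limits lie in $[n-1,n]$.
Hence, for small $t\neq0$ and $\theta$ near the segment, the roots of each sector remain separated into groups: one for the pair, and one for each other level.
Fix a small generic real $t$.

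We use the Krein signature (cf.\ \cite{GLR}).
For imaginary $\theta$, $H$ is self-adjoint for the indefinite form $\langle\cdot,(-1)^{\hat N}\cdot\rangle$.
A unit eigenvector in the group of a free level $c$ is close to the range of $P_c$, where the form is definite.
Its eigenvalue is therefore real.
A Puiseux series whose branches are real on both sides of its center has no fractional powers.
So these roots do not branch on the imaginary axis.

On the other hand, $(u_+-u_-)^2$ is holomorphic, real on the imaginary axis, and close to $1+4\alpha\theta^2$.
It has exactly one zero near the segment, which is simple and imaginary.
The loop that follows the axis from $0$ to this zero, encircles it and returns gives the transposition.
\end{proof}

\subsection{Residues at the crossings}

Call two roots equivalent if they are equal or their transposition lies in $G$.
This is a $G$-invariant equivalence relation.
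Let $B$ be the class of $z_\nu$.
It consists of conjugates of $z_\nu$, hence of simple roots of $\chi_\omega$.
Put
\[
F(z)=\chi_\omega(z)\Big/\prod_{z'\in B}(z-z').
\]
Theorem \ref{thm:ring} amounts to $F=1$ for every $\omega$.
Indeed, the $\chi_\omega$ are then irreducible, and they are distinct because their one-particle levels differ.

For a simple level $a$, we write $a\in B$ if $z_a\in B$.
In this case the stabilizer of $z_a$ preserves $B$, so the coefficients of $F$ are rational functions of $\mu,\epsilon,z_a$.
They are also locally bounded.
Hence they are holomorphic wherever $z_a$ is.

Let $m_c$ be the number of roots of $F$ attached to $c$, and let $\phi_c(\mu)$ be the coefficient of $\epsilon^2$ in their sum.
The function $\phi_c$ is holomorphic outside a finite set, and it is a sum of $m_c$ eigenvalues of $M_c(\mu)$.
Since $[S^+,S^-]=2\hat N-L$, we have
\begin{equation}\label{eq:infinity}
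\phi_c(\mu)=m_c(2N_c-L)\mu^{-1}+O(\mu^{-2})\qquad(\mu\to\infty).
\end{equation}

\begin{lemma}\label{lem:residue}
Suppose that some simple level $a\in B$ is free at $\mu_0$.
Then each $\phi_c$ has at most a simple pole at $\mu_0$, and
$\sum_{c\in\mathcal S}\mathrm{Res}_{\mu_0}\phi_c=0$
for every string $\mathcal S$ at $\mu_0$ of momentum $\omega$.
\end{lemma}
\begin{proof}
The constant $N_a$ is a simple eigenvalue of the corresponding matrix $K(\theta)$ for $\theta$ outside a finite set $\Sigma\not\ni0$.
Thus $z_a$, and with it $F$, is holomorphic in $(t,\theta)$ near $\{0\}\times(\CC\setminus\Sigma)$.

Let $z_0$ be the energy of $\mathcal S$.
Form the monic polynomial in $u$ whose roots are the $(z-z_0)/t$, where $z$ runs over the roots of $F$ near $z_0$.
Its coefficients are locally bounded, hence holomorphic at $t=0$.
Its value $\hat F(u,\theta)$ at $t=0$ divides $\det(u-K(\theta))$.
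So the coefficients of $\hat F$ are bounded near $\Sigma$ and grow polynomially, and $\hat F$ is a polynomial in $\theta$.
It factors into monic divisors $\hat F_{\mathcal S}$ of the polynomials $\det(u-K_{\mathcal S}(\theta))$.
The sum of the roots of $\hat F_{\mathcal S}$ is a polynomial of growth $O(|\theta|)$, so it has no $\theta^2$ term.

Near $(t,\theta)=(0,0)$, the sum of the roots of $F$ attached to $c\in\mathcal S$ is $m_cz_0+t\,g_c(t,\theta)$ with $g_c$ holomorphic.
Therefore $\phi_c(\mu_0+t)=t^{-1}[\theta^2]g_c(t,\theta)$.
Since $\sum_{c\in\mathcal S}g_c(0,\theta)$ is the sum of the roots of $\hat F_{\mathcal S}$, the lemma follows.
\end{proof}

\begin{cor}\label{cor:ends}
Under the same assumption, consider a string of two or three simple levels.
If one end is in $B$, so is the other.
\end{cor}
\begin{proof}
For a simple level, $\phi_c=0$ if $c\in B$, and $\phi_c=M_c$ otherwise.
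By Lemma \ref{lem:Cauchy}, the residues of the $M_c$ along the string are $(-\alpha,\alpha)$ or $(-\alpha,\alpha-\alpha',\alpha')$ with $\alpha,\alpha'>0$.
A subset with zero sum contains both ends or neither.
\end{proof}

\begin{prop}\label{prop:away}
We have $m_c=0$ whenever $N_c\neq L/2$.
Moreover, $\phi_c=0$ for all $c$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:transposition}, $\nu$ and $f_{n-1}$ are in $B$.
By \eqref{eq:muN}, the string of $f_N$ at $\mu_N$ is $(f_N,f_{N+1})$, or possibly $(f_n,f_{n+1},f_{n+2})$ when $L$ is even.
We apply Corollary \ref{cor:ends} repeatedly.
\begin{itemize}
\item At $\mu_{n-1}$, the level $\nu$ is free. Hence $f_n\in B$.
\item At $\mu_{n-2},\dots,\mu_1$, the level $f_n$ is free by \eqref{eq:muN}. Hence $f_{n-2},\dots,f_1\in B$.
\item At $\mu_n,\dots,\mu_{L-2}$, the level $f_1$ is free by \eqref{eq:muN} and Lemma \ref{lem:edge}. Hence $f_N\in B$ for all $N\neq L/2$.
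\end{itemize}
By Lemma \ref{lem:edge}, the assumption of Lemma \ref{lem:residue} now holds at every $\mu_0$.

Let $c\neq f_n$ be a level in $V_{n,\omega}$, and consider the string in which $(f_{n-1},c)$ crosses.
It ends at $c$ by Proposition \ref{prop:middle}.
A level $a$ preceding $f_{n-1}$ would have $j_a=2-j_c\leq0$, so $N_a=0$, contrary to Lemma \ref{lem:edge}.
Thus the string has two members, and $c\in B$.
The dual argument applies to $N_c=L-n$.

By Proposition \ref{prop:middle}, no string contains both a level with $N<n$ and a level with $N>n$.
Hence all residues of $\sum_{N_c<n}\phi_c$ vanish.
By \eqref{eq:infinity}, $\sum_{N_c<n}m_c(2N_c-L)=0$, so these $m_c$ are zero.
The same holds for $N_c>L-n$.

Finally, a string has at most one member with $N_c=L/2$.
So the remaining $\phi_c$ have no poles, and they vanish by \eqref{eq:infinity}.
\end{proof}

This proves Theorem \ref{thm:ring} for odd $L$.

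\section{Half-filling case}

Let $L=2N$, and suppose that $m_c>0$ for a level with $N_c=N$.

\begin{lemma}\label{lem:flat}
We have $E_c=-\Delta L/4$.
\end{lemma}
\begin{proof}
Put $\tilde J=J-L/4$.
Under the global $SU(2)$ action, the operators $A+A^*-2\tilde J$, $A-A^*$ and $A+A^*+4\tilde J$ have weight zero and spin $l=0,1,2$, respectively.
The map $O\mapsto[S^+,[O,S^-]]$ multiplies them by $-l(l+1)$.
Hence $[S^+,[H_0,S^-]]=-\partial(H_0+\Delta L/4)$, where
\[
\partial=(2p-\Delta)\partial_p+(2q-\Delta)\partial_q-4(p+q-\Delta)\partial_\Delta.
\]
Put $\tilde E=E_c+\Delta L/4$.
By \eqref{eq:M} and the Hellmann--Feynman formula,
\begin{equation}\label{eq:M3}
M_c(\mu)=-\mu^{-2}(\partial\tilde E)P_c+\mu^{-3}P_c\left(S^+\tilde H^2S^--S^-\tilde H^2S^+\right)P_c+O(\mu^{-4}).
\end{equation}
Since $\phi_c=0$, we get $\partial\tilde E=0$.
Write $E_c=E_I$.
At $\Delta=0$, \eqref{eq:first} turns this equation into $s_I=-2|s_I|^2/L$.
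As $|s_I|<L/2$, we have $s_I=0$, so $\tilde E$ vanishes at $\Delta=0$.
The vector field $\partial$ is generically transverse to $\Delta=0$, and therefore $\tilde E=0$.
\end{proof}

Let $\mathcal I$ be the set of all $I$ with $|I|=N$ and $E_I=-\Delta L/4$.

\begin{prop}\label{prop:zero}
The set $\mathcal I$ is empty unless $L=8$, in which case it has at most four elements.
\end{prop}
\begin{proof}
Suppose $\mathcal I\neq\emptyset$.
By Lemma \ref{lem:curve} (2), each $I\in\mathcal I$ is a union of packages, that is, $I=-I$.
In particular, $N$ is even and $L\geq8$.

Fix $\zeta$ with $\zeta^L=-1$.
Call two distinct elements of $I$ \textit{partners} if their product is $-\zeta^2$.
We claim that a set $I\in\mathcal I$ with $\zeta\notin I$ has no partners.
Put $p=1$ and
\[
\Phi=\sum_{I\in\mathcal I}\Theta_I(\zeta)\left(\Theta_I'(\zeta)+L\zeta^{L+N-1}\right).
\]
This is the trace of $\tau(\zeta)(\tau'(\zeta)+L\zeta^{L+N-1})$ on the kernel of $H_0+\Delta L/4$ in $V_N$, so it is rational in $q,\Delta$.
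Each summand is an eigenvalue of a polynomial matrix, so it is integral over $\CC[q,\Delta]$.
Hence $\Phi$ is a polynomial.

Substitute $q=\zeta^2+\eta$ and $\Delta=g\eta$, and write $I=\{\zeta_1,\dots,\zeta_N\}$.
For partners $\zeta_i,\zeta_j$, replace the unknown $x_j$ by $u$, where $x_ix_j=-\zeta^2+\eta(u-1)$.
The $i$-th Bethe equation, and the product of the $i$-th and $j$-th equations, take the form
\[
x_i^L=-\frac{u-gx_i}{u-gx_j}\,(1+O(g\eta)),\qquad u-1=O(g),
\]
with holomorphic error terms.
By the implicit function theorem, the solution is holomorphic at $(\eta,g)=(0,0)$.
At $\eta=0$, we have $x_i=\zeta_i$ if $\zeta_i$ has no partner, while partners satisfy
\begin{equation}\label{eq:partner}
x_ix_j=-\zeta^2,\qquad x_i=\zeta_i-g\,\frac{\zeta^2+\zeta_i^2}{L}+O(g^2).
\end{equation}

At $\eta=0$, \eqref{eq:TQ} gives
\[
\Theta_I(y)=(y^L+1)\prod_j\frac{\zeta^2+yx_j}{y-x_j}.
\]
The product does not depend on $g$, since two partners contribute $-\zeta^2$.
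Setting $g=0$ and grouping $\zeta_j$ with $-\zeta_j$, we see that its value at $y=\zeta$ is $\zeta^N$ if $\zeta\notin I$, and $-\zeta^N$ if $\zeta\in I$.
Thus the summands of $\Phi$ with $\zeta\in I$ are $O(\eta^2)$.
For the others, we expand \eqref{eq:TQ} at $y=\zeta$ to first order in $\Delta$, and obtain
\[
\Phi=2L\zeta^{L+2N-2}\,\eta g\sum_{I\in\mathcal I,\ \zeta\notin I}\ \sum_j\left.\frac{x_j-\zeta}{x_j+\zeta}\right|_{\eta=0}+O(\eta^2).
\]
Since $\Phi$ is a polynomial in $\eta$ and $g\eta$, the double sum does not depend on $g$.
By \eqref{eq:partner}, partners $\zeta e^{i\vartheta}$ and $-\zeta e^{-i\vartheta}$ contribute $(4\zeta/L)\cot^2\vartheta$ to its derivative at $g=0$.
Here $\cot\vartheta\neq0$, because partners are distinct.
These terms cannot cancel, which proves the claim.

Let $I\in\mathcal I$ and $\zeta\notin I$.
By the claim and $I=-I$, the set $I$ contains at most one element of each of the $N-2$ pairs $\{\zeta\xi,\zeta/\xi\}$ with $\xi^L=1$ and $\xi^4\neq1$.
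As $|I|=N$, it contains exactly one element of each pair, and also $\pm i\zeta$.
Hence $iI$ is the complement $I^c$, and the statement about the pairs holds for $\zeta\in I$ as well.
For $\xi=e^{2\pi i/L}$, this gives $\xi^2I=I^c$.
If $L>8$, it also gives $\xi^4I=I^c$, which is absurd.
If $L=8$, only four sets satisfy $iI=I^c$.
\end{proof}

It remains to treat $L=8$.
By the Appendix, $c$ then has multiplicity two, and the coefficient of $\mu^{-3}$ in \eqref{eq:M3} is invertible on the range of $P_c$.
The class $B$ contains more than half of the roots of $\chi_\omega$, so it is $G$-invariant.
Therefore $F$ is a polynomial in $z,\mu,\epsilon$ of total degree $m_c$.
Expand it in powers of $z-E_c-4\mu$.
The $i$-th coefficient from the top has degree at most $i$ and is divisible by $\epsilon^{2i}$.
Hence $F=(z-E_c-4\mu)^{m_c}$, and $M_c(\mu)$ is singular for all $\mu$.
This contradicts \eqref{eq:M3} and completes the proof of Theorem \ref{thm:ring}.

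\section{Higher-dimensional lattices}

In this section, we assume
\begin{equation}\label{eq:size}
D\geq2,\qquad L_2,\dots,L_D\geq2,\qquad L\geq60\log_2(4\ell),\quad\text{where }\ell=L_2\cdots L_D.
\end{equation}
For each $D$, this holds for all large cubic lattices.
Let $\be_1,\dots,\be_D$ be the unit vectors.
The lattice consists of $\ell$ \textit{lines} in the direction $\be_1$.
Let $\cH$ be the complex vector space spanned by the sums of all translates of operators supported on the rectangles
\[
\{0,\dots,99\}\be_1+\{0,1\}\be_i\qquad(2\leq i\leq D).
\]

\begin{thm}\label{thm:torus}
The characteristic polynomial of the generic element of $\cH$ has simple roots.
For any momenta $k,k'$, its Galois group over $\CC(\cH)$ is transitive on the pairs $(z,z')$ of distinct roots belonging to $V_k$ and $V_{k'}$, respectively.
\end{thm}

\subsection{Pairs of eigenvalues}

For a subspace $\cH'\subset\cH$, take an orbit of the Galois group over $\CC(\cH')$ on pairs of eigenvalues.
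The product $\Psi=\prod(u-z-vz')$ over the orbit is a polynomial in $u,v$ and $H\in\cH'$.
Let $Y$ be the set of all $(H,z,z')\in\cH'\times\CC^2$ such that $u-z-vz'$ divides $\Psi(H)$.
We call $Y$ a \textit{component over $\cH'$}.
The definition gives the following properties.
\begin{itemize}
\item The fibers of $Y$, counted with multiplicity, depend continuously on $H$.
\item Each of the two projections of $Y$ to $\cH'\times\CC$ is the zero set of an irreducible factor of the characteristic polynomial.
\item The part of $Y$ above a smaller subspace is a union of components over that subspace.
\item If $z$ and $z'$ are simple eigenvalues of $H$, only one component over $\cH'$ contains $(H,z,z')$.
\end{itemize}

Let $\cD\subset\cH$ be the subspace of diagonal operators.
Two configurations have the same \textit{type} if every $Z\in\cD$ takes the same value on them.
The components over $\cD$ are
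\[
[C,C']=\{(Z,Z(C),Z(C'))\;;\;Z\in\cD\}.
\]

\begin{lemma}\label{lem:move}
Let $Y\supset[C,C']$ be a component over $\cH$, and let $\cD\subset\cH'\subset\cH$.
Let $W\ni C$ and $W'\ni C'$ be $\cH'$-invariant subspaces, each spanned by a union of types.
Then there is a component $Y'$ over $\cH'$ with $[C,C']\subset Y'\subset Y$, on which $z$ and $z'$ are eigenvalues on $W$ and $W'$.

Let $f$ be the irreducible polynomial defining the first projection of $Y'$.
If $z-Z(C_1)$ divides $f|_{\cD}$, then $Y\supset[C_1,C_1']$ for some $C_1'\in W'$.
The same holds with the coordinates exchanged.
\end{lemma}
\begin{proof}
Choose $Z\in\cD$ that separates all types, and a component $Y'\subset Y$ through $(Z,Z(C),Z(C'))$.
Since $Z(C)$ is not an eigenvalue of $Z$ on $V/W$, the polynomial $f$ divides the characteristic polynomial on $W$.
The same applies to $W'$.
For the second statement, lift $(Z,Z(C_1))$ to $Y'$, and take a component over $\cD$ contained in $Y'$ through the lift.
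\end{proof}

\subsection{Backgrounds and heads}

We encode a sparse background and movable heads in the same qubits.
Heads driven by translation-invariant rules are familiar from Hamiltonian complexity \cite{GI}.
Here they serve to generate monodromy.

A \textit{background} is a configuration $\beta$ in which any two points on the same line are at distance at least $30$.
For $x\in\Lambda$, put
\[
w_1(x)=x+\{0,1,3\}\be_1,\qquad w_2(x)=x+\{0,4,9\}\be_1,\qquad U(x)=x+\{-9,\dots,18\}\be_1.
\]
Two different sets $w_a(x)$ share at most one site.
A configuration $C$ has a \textit{head} $(a,x)$, of \textit{kind} $a$, if the symmetric difference $C\triangle w_a(x)$ has at most one point in $U(x)$.

\begin{lemma}\label{lem:decode}
Let $C$ be obtained from a background by flipping $w_a(x)$ for all $(a,x)$ in a set $\mathcal T$.
Suppose that members of $\mathcal T$ on the same line are at distance at least $29$.
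Then $\mathcal T$ is the set of heads of $C$.
\end{lemma}
\begin{proof}
The window $U(x)$ contains at most one point of the background.
If $(a,x)\in\mathcal T$, no other flipped set meets $U(x)$, so $(a,x)$ is a head.
Conversely, let $(a,x)$ be a head.
At least two sites of $w_a(x)$ lie in $C$, so one of them lies in some $w_{a'}(x')$ with $(a',x')\in\mathcal T$.
This set is contained in $U(x)$, and no other flipped set meets $U(x)$.
If $(a',x')\neq(a,x)$, then $C\triangle w_a(x)$ has at least $4-1$ points in $U(x)$, which is a contradiction.
\end{proof}

Let $\beta(C)$ be obtained from $C$ by flipping the sets of all its heads.
Its value at a site depends only on the sites of the same line within distance $18$.
Call $C$ \textit{valid} if $\beta(C)$ is a background, and any two heads on equal or neighboring lines are at distance at least $30$ in the first coordinate.
The number of violations of these conditions is an operator in $\cD$.

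Let $W_0$ be the span of the backgrounds.
Let $W_1$ be the span of the valid configurations with one head, that is, of the
\[
|\beta,a,x\rangle=\beta\triangle w_a(x).
\]
Both are spanned by unions of types.
The type of $|\beta,a,x\rangle$ determines $a$, $|\beta|$, and whether $x\in\beta$.

The following operators on $W_1$, and their adjoints on $W_1$, are restrictions of elements of $\cH$:
\begin{align*}
T_{a'a,\be}&:\ |\beta,a,x\rangle\mapsto|\beta,a',x+\be\rangle&&(\be=0,\pm\be_1,\dots,\pm\be_D),\\
R_1&:\ |\beta,1,x\rangle\mapsto|\beta\setminus\{x\},2,x\rangle&&(x\in\beta),\\
R_2&:\ |\beta,1,x\rangle\mapsto|\beta,2,x\rangle&&(x\in\beta).
\end{align*}
Basis vectors not listed are sent to zero.
Indeed, each operator is a sum over $x$ of a local test followed by flips.
The longest test is the one for $R_1^*$.
It checks that $\beta(C)$ has no point on the line within distance $29$ of $x$, and it involves $95$ sites.

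\subsection{Proof of Theorem \ref{thm:torus}}

Let $Y$ be a component over $\cH$ whose coordinates are eigenvalues on $V_k$ and $V_{k'}$.

\begin{lemma}\label{lem:step1}
$Y$ contains $[\beta,\beta']$ for some backgrounds $\beta,\beta'$.
\end{lemma}
\begin{proof}
Let $\cH'$ consist of the sums over all lines of one translation-invariant ring Hamiltonian $h$, whose terms act on $100$ consecutive sites.
These $h$ include \eqref{eq:H}.
By Theorem \ref{thm:ring} and specialization, the Galois group of the generic $h$ is the product of the symmetric groups of its momentum sectors.
A component $Y'\subset Y$ over $\cH'$ comes from a pair of sums of $\ell$ eigenvalues of $h$.
At most $2\ell$ eigenvalues of $h$ occur in them.

Let $h_0$ count the pairs of particles at distance less than $30$ on the ring.
There are at least $2^{L/60-1}\geq2\ell$ subsets of $30\ZZ\cap[0,L/2)$ containing $0$.
Each has a unique longest gap, which ends at $0$, so all their translates are distinct.
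Hence $h_0$ has at least $2\ell$ zero eigenvalues in every momentum sector.

Fix a specialization of the eigenvalues of $h$ to those of $h_0$.
Some element of the Galois group sends all the eigenvalues occurring in our pair to eigenvalues that specialize to zero.
Thus $(Z_0,0,0)\in Y$, where $Z_0\in\cD$ is the sum of $h_0$ over the lines.
A component over $\cD$ through this point has the required form.
\end{proof}

\begin{lemma}\label{lem:step2}
$Y$ contains $[C,C']$ for some configurations $C,C'\in W_1$.
\end{lemma}
\begin{proof}
We use an operator whose ground states have no head or one delocalized head, like the parent Hamiltonians of the W state \cite{GT}.
Let $\iota_x$ flip $w_1(x)$, and let $\Pi_x$ project onto the configurations with a head $(1,x)$.
Join $C$ and $\iota_x\iota_{x+\be_i}C$ by an edge if the first has a head $(1,x)$ and the second has a head $(1,x+\be_i)$.
Let $H_1\in\cH$ be the sum of the non-negative Laplacian of this graph, the number of violations of validity, and the number of heads of kind $2$.

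By Lemma \ref{lem:decode}, moving a head of kind $1$ of a valid configuration by one step is always an edge.
If there are two such heads, we can move one towards the other until the configuration becomes invalid.
Hence the kernel of $H_1\geq0$ has the orthonormal basis
\[
\beta,\qquad u_\beta=|\Lambda|^{-1/2}\sum_x|\beta,1,x\rangle,
\]
where $\beta$ runs over the backgrounds.
Moreover, $H_1$ preserves $W_1$.

Put $Q=\sum_x\Pi_x$ and $X_1=\sum_x(\iota_x\Pi_x+\Pi_x\iota_x)$, and consider
\[
H(\vartheta)=H_1+t\,(Q\cos\vartheta+X_1\sin\vartheta),\qquad0\leq\vartheta\leq\pi.
\]
The compression of the bracket to $\ker H_1$ is a direct sum of copies of
\[
\begin{pmatrix}0&|\Lambda|^{1/2}\sin\vartheta\\ |\Lambda|^{1/2}\sin\vartheta&\cos\vartheta\end{pmatrix},
\]
whose eigenvalues are distinct for every $\vartheta$.
So, for small $t>0$, the lowest $\dim W_0$ eigenvalues of $H(\vartheta)$ stay separated from the others.
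They all equal $0$ at $\vartheta=0$.
They all equal $-t$ at $\vartheta=\pi$, with eigenvectors $u_\beta$.

Apply Lemma \ref{lem:move} to $[\beta,\beta']$, with $\cH'=\cD+\CC H_1$ and $W=W'=W_0$.
This gives $(H(0),0,0)\in Y$.
By continuity of the fibers, $(H(\pi),-t,-t)\in Y$.
Since $-t$ is not an eigenvalue of $H(\pi)$ on $V/W_1$, a component over $\cH'$ through this point consists of eigenvalues on $W_1$.
Take one contained in $Y$, and restrict it to $\cD$.
\end{proof}

Let $\mathbf 1$ and $\mathbf 2$ be the types of $|\emptyset,1,x\rangle$ and $|\emptyset,2,x\rangle$.

\begin{lemma}\label{lem:step3}
$Y$ contains $[\mathbf 1,\mathbf 1]$ or $[\mathbf 1,\mathbf 2]$.
\end{lemma}
\begin{proof}
We use Lemma \ref{lem:move} to change one coordinate, of the type of $|\beta,a,x\rangle$, in two ways.
The other coordinate remains in $W_1$.

(i) If $\beta\neq\emptyset$, we can arrange $x\in\beta$ without changing $a$ and $|\beta|$.
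To see this, let $\cH'$ be spanned by $\cD$ and the shifts $T_{aa,\pm\be_i}$.
The polynomial $f$ divides the characteristic polynomial on a block $\mathrm{span}\{|\beta_1,a,x\rangle\;;\;x\in\Lambda\}$ with $|\beta_1|=|\beta|$.
Let $Z_1\in\cD$ be the indicator of $x\in\beta_1$ on this block.
A generic Hermitian combination $S$ of the shifts has simple spectrum on the block, with plane waves as eigenvectors.
Hence every eigenvalue of $S+tZ_1$ has derivative $|\beta_1|/|\Lambda|>0$ at $t=0$.
The sum of the roots of $f$ is a linear function on $\cH'$, so it is positive at $Z_1$.
Therefore $f|_{\cD}$ has a factor $z-Z(C_1)$ with $Z_1(C_1)=1$.

(ii) Let $R$ be $R_1$, $R_2$ or $T_{21,0}$, and let $\cH'=\cD+\CC(R+R^*)$.
On $W_1$, this family has blocks of size one and two.
A block of size two has the irreducible characteristic polynomial $(z-Z(C))(z-Z(RC))-t^2$.
So we can apply $R$ or $R^*$ whenever it is non-zero on all configurations of the current type.

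If $\beta\neq\emptyset$, we use (i), then $R_2^*$ if $a=2$, and then $R_1$.
This removes one point of $\beta$ and leaves a head of kind $2$.
Repeating, we bring any type in $W_1$ other than $\mathbf 1$ to $\mathbf 2$.
Using also $T_{21,0}^*$, we first bring the first coordinate to $\mathbf 1$.
Then we treat the second coordinate.
The span of $\mathbf 1$ is invariant under the shifts, $R_1+R_1^*$ and $R_2+R_2^*$, so the first coordinate stays at $\mathbf 1$.
\end{proof}

Now let $\cH'$ be spanned by $\cD$ and all $T_{a'a,\be}$, and let $W$ be the span of $\mathbf 1$ and $\mathbf 2$.
An element of $\cH'$ acts on $W\cap V_k$ by a $2\times2$ matrix $h(k)$.
For any two different momenta, the corresponding pair of matrices takes all possible values.
Hence, for generic $H\in\cH'$, the eigenvalues on $W$ are distinct.
They also differ from the eigenvalues on $V/W$, as they already do for generic $Z\in\cD$.

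By Lemmas \ref{lem:step3} and \ref{lem:move}, $Y$ contains a component over $\cH'$ formed by eigenvalues of $h(k)$ and $h(k')$.
There is one such component if $k\neq k'$, and there are two if $k=k'$.
Each has points where both coordinates are simple eigenvalues on $V$, so it is contained in only one component over $\cH$.
It follows that all roots over $\cH$ are simple.
It also follows that there is one orbit of pairs if $k\ne k'$, and at most two if $k=k'$.
In the latter case, these must be the diagonal and its complement.
This proves Theorem \ref{thm:torus}.

\section{Application to resonances}

\begin{thm}\label{thm:main}
Let $\mathcal K$ be a real vector space of translation-invariant Hermitian operators on $V$.
Assume one of the following.
\begin{enumerate}
\item $D=1$, $L\geq5$, and $\mathcal K$ contains the Hermitian operators of the form \eqref{eq:H}.
\item \eqref{eq:size} holds, and $\mathcal K$ contains the Hermitian elements of $\cH$.
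\end{enumerate}
Let $H'$ be any translation-invariant Hermitian operator.
Then Lebesgue almost every $H\in H'+\mathcal K$ has the following property.
If its eigenvalues satisfy $\sum_ac_aE_a=0$ with $c_a\in\ZZ$, then $c_a$ is constant on each momentum sector.
\end{thm}
\begin{proof}
We first consider the roots in Theorem \ref{thm:ring} or \ref{thm:torus}, with Galois group $G$, and use a standard averaging (cf.\ \cite{Gir}).
Suppose $\sum_zc_zz=0$, and put $\gamma(x,z)=\sum_{g\in G}c_{gx}c_{gz}$.
Then $\sum_z\gamma(x,z)z=0$ for every root $x$.
By transitivity on pairs, $\gamma(x,z)$ depends only on the two momenta and on whether $x=z$.
Subtract the relations for two roots $x\neq x'$ of the same momentum.
We get $\gamma(x,x)=\gamma(x,x')$, that is, $\sum_g(c_{gx}-c_{gx'})^2=0$.
Hence $c_x=c_{x'}$.

The rest follows \cite{KLW,HH}.
Let $c$ be non-constant on some sector.
The product of $\sum_ac_{\sigma a}E_a$ over all permutations $\sigma$ preserving the sectors is a homogeneous polynomial $R_c$ on the space of translation-invariant operators.
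We have shown that $R_c$ is not identically zero on $\mathcal K\otimes\CC$, and hence on $\mathcal K$.
The polynomial $K\mapsto R_c(H'+K)$ has top degree part $R_c(K)$, so its zero set in $\mathcal K$ has measure zero.
There are only countably many $c$.
\end{proof}

Let $m_\Lambda$ be the number of translation orbits of configurations that have $|\Lambda|$ elements.
A non-trivial translation fixes at most $2^{|\Lambda|/2}$ configurations, so $m_\Lambda\geq2^{|\Lambda|}/|\Lambda|-2^{|\Lambda|/2}$.
For the rings with $L=5,6,7$, we have $m_\Lambda=6,9,18$.

\begin{cor}\label{cor:order}
In Theorem \ref{thm:main}, almost every $H$ satisfies the $r$-th no-resonance condition for all $r<m_\Lambda$.
In particular, its spectrum and its gaps are non-degenerate.
\end{cor}
\begin{proof}
A violation gives a non-zero relation in which the positive coefficients add up to at most $r$, and the negative ones to at least $-r$.
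Such a relation cannot be constant on the sectors, each of which has dimension at least $m_\Lambda$.
\end{proof}

Thus the assumptions of non-degenerate spectrum and gaps in \cite{Rei,LPSW,HH,PC} hold almost surely after an arbitrarily small random perturbation in $\mathcal K$.
For nearest-neighbor rings, neither the order $m_\Lambda$ nor the condition $L\geq5$ can be improved.

\begin{example}[The first resonance of a nearest-neighbor ring]\label{ex:sharp}
Let $H$ be any translation-invariant nearest-neighbor Hamiltonian on a ring with $L\geq3$.
Its trace on $V_\omega$ does not change when $H$ is averaged over the global $SU(2)$.
The average is a Heisenberg Hamiltonian plus a constant, so it commutes with the reflection.
Hence the traces on $V_\omega$ and $V_{\bar\omega}$ agree.
For a primitive $\omega$, both sectors have dimension $m_\Lambda$.
Thus the $m_\Lambda$-th no-resonance condition always fails.
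\end{example}

\begin{example}[Rings with $L=3$ and $L=4$]
For $L=3$, we have $m_\Lambda=2$, so the gaps of a nearest-neighbor ring are always degenerate.
For $L=4$, the sectors $V_{\pm i}$ are spin-one representations on which $J=L/4$.
By rotation, the scalar and spin-two parts of a traceless nearest-neighbor Hamiltonian vanish there.
The remaining vector part has a zero eigenvalue in each of the two sectors, so the spectrum is always degenerate.
\end{example}

\appendix

\section{Computation for $(L,N)=(8,4)$}

We denote the values of $\psi\in V_{4,1}$ on the ten translation orbits as follows.
\[
\begin{array}{c|c|c||c|c|c}
C&\psi(C)&(A\psi)(C)&C&\psi(C)&(A\psi)(C)\\\hline
11110000&f&a_+&11001100&\gamma&2b_+\\
11101000&a_+&\alpha+\beta&11001010&b_+&h+\alpha+\beta\\
10111000&a_-&f+g&11010100&b_-&2g+\gamma\\
11100100&\alpha&a_-+b_-&11010010&g&2b_++a_+\\
11011000&\beta&a_-+b_-&10101010&h&4b_-
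\end{array}
\]
The action of $A^*$ is obtained by exchanging the indices $+$ and $-$.
From the table, $\tilde H=H_0+2\Delta$ annihilates the two vectors with non-zero values
\[
\psi_1:\ \alpha=1,\ \beta=-1;\qquad\qquad
\psi_2(p,q):\ f=-g=\tfrac12\gamma=p^2-q^2,\ \ a_+=-\Delta p,\ \ a_-=\Delta q.
\]
Hence, for $\xi=1$ and $\xi=e^{\pi i/4}$, the vectors $\Xi\psi_1$ and $\Xi\psi_2(\xi p,\bar\xi q)$ lie in the kernel of $\tilde H$ and have momentum $\xi^4=\pm1$.
By Proposition \ref{prop:zero}, these four vectors span the kernel on $V_4$.

Consider the $2\times2$ matrix of the form $\langle\cdot,M\cdot\rangle$ on the two vectors of one momentum, where $M=S^+\tilde H^2S^--S^-\tilde H^2S^+$.
Its determinant is a polynomial in $p,q,\Delta$ with algebraic coefficients.
It suffices to show that this polynomial is not zero.

Let $\Delta=1$ and $q=\bar p$, and let $p\to0$ along a non-real ray.
Then $\tilde H\to2-J$.
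Between configurations with $J=2$, the limit of $M$ has the following entries.
The off-diagonal entries are $1$ for the hops $0100\leftrightarrow0010$, $-1$ for the hops $1101\leftrightarrow1011$, and $0$ otherwise.
The diagonal entries at $11100100$ and $11011000$ are $2$ and $-2$.
Therefore
\[
\langle\Xi\psi_1,M\Xi\psi_1\rangle\to0,\qquad
|p|^{-1}\langle\Xi\psi_2,M\Xi\psi_1\rangle\to16\,\frac{p-\bar p}{|p|}\neq0,
\]
and $|p|^{-2}\langle\Xi\psi_2,M\Xi\psi_2\rangle$ stays bounded.
So the determinant is non-zero for small $p$.

\begin{thebibliography}{99}

\bibitem{vN}
J. von Neumann, Beweis des Ergodensatzes und des $H$-Theorems in der neuen Mechanik, Z. Phys. 57, 30 (1929).

\bibitem{Tas}
H. Tasaki, From quantum dynamics to the canonical distribution: general picture and a rigorous example, Phys. Rev. Lett. 80, 1373 (1998).

\bibitem{Rei}
P. Reimann, Foundation of statistical mechanics under experimentally realistic conditions, Phys. Rev. Lett. 101, 190403 (2008).

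\bibitem{LPSW}
N. Linden, S. Popescu, A.J. Short, and A. Winter, Quantum mechanical evolution towards thermal equilibrium, Phys. Rev. E 79, 061103 (2009).

\bibitem{GE}
C. Gogolin and J. Eisert, Equilibration, thermalisation, and the emergence of statistical mechanics in closed quantum systems, Rep. Prog. Phys. 79, 056001 (2016).

\bibitem{Mark}
D.K. Mark et al., Maximum entropy principle in deep thermalization and in Hilbert-space ergodicity, Phys. Rev. X 14, 041051 (2024).

\bibitem{LPC}
W. Lee, S. Pilatowsky-Cameo, and S. Choi, Sustained growth of quantum circuit complexity in many-body Hamiltonian dynamics, arXiv:2609.26885.

\bibitem{Huang}
Y. Huang, Extensive entropy from unitary evolution, arXiv:2104.02053.

\bibitem{HH}
Y. Huang and A.W. Harrow, Instability of localization in translation-invariant systems, arXiv:1907.13392.

\bibitem{PC}
S. Pilatowsky-Cameo and S. Choi, Quantum thermalization must occur in translation-invariant systems at high temperature, arXiv:2409.07516.

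\bibitem{KLW}
J.P. Keating, N. Linden, and H.J. Wells, Spectra and eigenstates of spin chain Hamiltonians, Commun. Math. Phys. 338, 81 (2015).

\bibitem{ST}
N. Shiraishi and H. Tasaki, Nature abhors a vacuum: A simple rigorous example of thermalization in an isolated macroscopic quantum system, arXiv:2310.18880.

\bibitem{BM}
O.R. Bellwood and W.J. Munro, Algebraic structure of finite-size Bethe solutions in the Heisenberg chain, arXiv:2605.05589.

\bibitem{Pro}
S. Prolhac, Riemann surface for TASEP with periodic boundaries, J. Phys. A: Math. Theor. 53, 445003 (2020).

\bibitem{IM}
S. Iwao and K. Motegi, Bethe roots for periodic TASEP and algebraic curve, arXiv:2504.19690.

\bibitem{GM}
O. Golinelli and K. Mallick, Spectral degeneracies in the totally asymmetric exclusion process, J. Stat. Phys. 120, 779 (2005).

\bibitem{Kato}
T. Kato, Perturbation theory for linear operators, 2nd ed., Springer, Berlin (1976).

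\bibitem{Bax}
R.J. Baxter, Exactly solved models in statistical mechanics, Academic Press, London (1982).

\bibitem{Nol}
I.M. Nolden, The asymmetric six-vertex model, J. Stat. Phys. 67, 155 (1992).

\bibitem{GS}
L.-H. Gwa and H. Spohn, Bethe solution for the dynamical-scaling exponent of the noisy Burgers equation, Phys. Rev. A 46, 844 (1992).

\bibitem{CIKT}
F. Colomo, A.G. Izergin, V.E. Korepin, and V. Tognetti, Temperature correlation functions in the XX0 Heisenberg chain. I, Theor. Math. Phys. 94, 11 (1993).

\bibitem{GLR}
I. Gohberg, P. Lancaster, and L. Rodman, Indefinite linear algebra and applications, Birkh\"auser, Basel (2005).

\bibitem{GI}
D. Gottesman and S. Irani, The quantum and classical complexity of translationally invariant tiling and Hamiltonian problems, Theory of Computing 9, 31 (2013).

\bibitem{GT}
L. Gioia and R. Thorngren, W state is not the unique ground state of any local Hamiltonian, arXiv:2310.10716.

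\bibitem{Gir}
K. Girstmair, Linear relations between roots of polynomials, Acta Arith. 89, 53 (1999).

\end{thebibliography}
\end{document}
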